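\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.6in,8.2in},centering]{geometry}
\usepackage{parskip}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{thmx}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Uniform exponential mixing for viscous Anosov flows]{Uniform exponential mixing for viscous perturbations of Anosov flows}
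\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adding a viscosity $\nu\Delta$ to the generator of an Anosov flow produces an elliptic operator with a spectral gap $\gamma(\nu)>0$. For contact flows, Dyatlov and Zworski showed that this gap stays open as $\nu\to0$. For other exponentially mixing flows the known general bound, valid when the volume is preserved, is of order $|\log\nu|^{-2}$.

We prove that the gap stays open for every topologically mixing smooth Anosov flow in dimension three, and that correlations decay exponentially with constants independent of $\nu$. No invariant contact form or volume is needed. The same holds in any dimension for transitive flows which have a $C^{1+\beta}$ stable bundle and are not jointly integrable. The proof reduces the diffusion to a random time change of the flow, and controls this time change by a fractal uncertainty principle for the temporal distance function.
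\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold and $X$ a $C^\infty$ vector field generating a transitive Anosov flow $\varphi_t$, with splitting $TM=E^s\oplus\R X\oplus E^u$. We study the transport equation with viscosity $\nu>0$,
\begin{equation}\label{eq:main}
\partial_tu=Xu+\nu\Delta u,\qquad u(\cdot,0)=f .
\end{equation}
Its solution is $P_t^\nu f$, where $P^\nu_t$ is the Markov semigroup of the flow perturbed by a Brownian motion of size $\sqrt\nu$. There is a unique stationary probability $\mu_\nu$, and $P^\nu_tf$ converges to $\mu_\nu(f)$ at an exponential rate $\gamma(\nu)$, the spectral gap of $X+\nu\Delta$.

Kifer \cite{Kif} proved that $\mu_\nu$ tends to the SRB measure $\mu_0$ as $\nu\to0$. The corresponding problem for the rate of mixing is whether $\gamma(\nu)$ stays bounded away from zero. For Anosov diffeomorphisms this follows from the stability of isolated resonances (\cite{BKL}, \cite{GL}). For flows, Dyatlov and Zworski \cite{DZ} showed that the eigenvalues of $X+\nu\Delta$ converge to the Pollicott--Ruelle resonances on compact sets. This leaves room for eigenvalues which approach the imaginary axis while escaping to infinity. They excluded such eigenvalues for \emph{contact} flows, and Tao and Zworski \cite{TaZ} deduced in that case
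\begin{equation}\label{eq:tz}
\|P^\nu_tf-\bar f\|_{L^2}\le C\nu^{-K}e^{-\gamma t}\|f\|_{L^2},
\end{equation}
where $\bar f$ is the mean of $f$. Uniform rates are also known for a class of partially expanding maps \cite{NW} and for some velocity fields that are random in time \cite{BBP}.

At $\nu=0$, exponential mixing is known well beyond the contact class. Following Dolgopyat \cite{Dol} and Tsujii \cite{Tsu}, Tsujii and Zhang \cite{TZ} proved it for all topologically mixing smooth Anosov flows in dimension three. Butterley and War \cite{BW} proved it when $E^s$ is $C^{1+\beta}$ and $E^s,E^u$ are not jointly integrable. Deterministic perturbations of generic three-dimensional time-one maps are treated in \cite{TZ2}. With viscosity, the best bound we know of for these flows is the general one of \cite{CDE} and \cite{FI}, which needs an invariant volume and gives
\[
\gamma(\nu)\ge c\,|\log\nu|^{-2}.
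\]
We obtain a bound independent of $\nu$ for all smooth flows in the classes of \cite{TZ} and \cite{BW}.

\subsection*{Statement of the main result}

\begin{assumption}\label{as}
The bundles $E^s$ and $E^u$ are not jointly integrable, and one of the following holds:
\begin{enumerate}
\item[(a)] $\dim M=3$;
\item[(b)] $E^s$ is of class $C^{1+\beta}$ for some $\beta\in(0,1)$.
\end{enumerate}
\end{assumption}

In dimension three the assumption is equivalent to topological mixing \cite{Pla}. Case (b) contains open sets of flows in higher dimensions \cite{BW}.

\begin{thmx}\label{thm}
Under Assumption~\ref{as} there are $\gamma,\nu_0,C,K>0$ such that for all $\nu\in(0,\nu_0)$ and $t\ge0$,
\begin{equation}\label{eq:gap}
\|P^\nu_tf-\mu_\nu(f)\|_\infty\le C\nu^{-K}e^{-\gamma t}\|f\|_\infty
\end{equation}
and
\begin{equation}\label{eq:mix}
\Big|\int g\,P^\nu_tf\,d\vol-\mu_\nu(f)\int g\,d\vol\Big|\le Ce^{-\gamma t}\|f\|_{C^1}\|g\|_{C^1}.
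\end{equation}
In particular, every nonzero eigenvalue of $X+\nu\Delta$ has real part at most $-\gamma$.
\end{thmx}

If $X$ preserves the Riemannian volume, interpolation between \eqref{eq:gap} and the trivial $L^1$ bound gives \eqref{eq:tz}. A power of $\nu$ is unavoidable in \eqref{eq:gap}, because the diffusion follows the deterministic orbit for a time of order $|\log\nu|$.

For transitive flows in dimension three the answer is complete. The remaining flows are suspensions with constant roof, and \eqref{eq:mix} fails for them, as one sees by letting $\nu\to0$. We do not treat all flows in higher dimensions, where the problem contains the Bowen--Ruelle conjecture on exponential mixing. Conditions (a) and (b) enter only through Proposition~\ref{prop:bilinear}, so Theorem~\ref{thm} holds for any transitive flow satisfying that estimate.

\subsection*{Discussion of the result and the method}

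Put $h=\sqrt\nu$. Let $\alpha$ be the invariant one-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$, and set
\[
V_t(p)=2\int_0^t|\alpha|^2(\varphi_{t'}p)\,dt'.
\]
A wave of frequency $b$ along the flow is damped by the factor $e^{-h^2b^2V_t/2}$. This factor depends on the orbit, so it may disturb the cancellation between orbits which causes mixing. When $hb$ is small but not polynomially small, the damping alone is too weak to give a uniform rate. It is also too strong to be treated as a perturbation of the inviscid estimates, which lose a power of $b$. We therefore need cancellation that survives a change in the weights of the orbits. The proof has four steps.

\begin{enumerate}
\item[Step 1.] We bound an oscillatory integral whose phase is the temporal distance and whose amplitude is an arbitrary bounded function of the past.
\item[Step 2.] We deduce an expansion of the inviscid correlations weighted by $e^{-\theta V_t}$, uniformly in small $\theta$.
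\item[Step 3.] We show that over times $T$ of order $\log(1/h)$, the noise acts, up to an error $h^c$, as a Gaussian shift along the flow with variance $h^2V_T$.
\item[Step 4.] We conclude that $P^\nu_t$ contracts by a factor $h^c$ in time $C\log(1/h)$. The Markov property turns this into a rate independent of $h$.
\end{enumerate}

Step 1 builds on two earlier ideas. Approximating the temporal distance by means of normal forms is due to Tsujii and Zhang (\cite{Tsu}, \cite{TZ}). The induction on scales is Dolgopyat's, in the form given to it by Dyatlov and Jin \cite{DJ}. Wu \cite{Wu} has recently used finite-rank expansions and rectangles of many shapes to obtain inviscid estimates, uniform in the potential, for contact flows and frame flows. Our additional geometric input is a doubling property of the temporal distance on \emph{every} Markov rectangle (Proposition~\ref{prop:doubling}). Step 2 follows the usual transfer operator scheme (\cite{Dol}, \cite{PP}).

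\subsection*{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:symb} recalls the symbolic model and states Proposition~\ref{prop:bilinear}, the estimate of Step 1.
\item Section~\ref{sec:weight} treats the weighted correlations of the inviscid flow.
\item Section~\ref{sec:visc} reduces the viscous equation to a random time change.
\item Section~\ref{sec:contr} proves Theorem~\ref{thm}, given Proposition~\ref{prop:bilinear}.
\item Sections~\ref{sec:temp} and~\ref{sec:dolg} prove that proposition.
\end{itemize}
The letters $C,c$ denote positive constants which may change from line to line and never depend on $\nu$.

\section{Symbolic dynamics and the temporal distance}\label{sec:symb}

We use the following standard facts (\cite{Bow}, \cite{Rat}, \cite{BR}, \cite{PP}).

There are finitely many small smooth discs $D_a$ transverse to the flow, Markov rectangles $R_a\subset D_a$, a mixing subshift of finite type $(\Sigma,\sigma)$ and a H\"older coding $\pi:\Sigma\to\bigcup R_a$. On each transition, the return map $\cR$ and the return time $r$ extend smoothly to a neighborhood in the disc. We also regard $r$ as a function on $\Sigma$. In dimension three, each $R_a$ can be taken to be the product of a stable arc and an unstable arc.

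We measure H\"older regularity by the norm $\|v\|_\lambda=\|v\|_\infty+|v|_\lambda$. Here $|v|_\lambda$ is the least constant such that $v$ varies by at most $|v|_\lambda\lambda^n$ over sequences agreeing on $[-n,n]$, and $\lambda<1$ is fixed close enough to $1$. By Sinai's lemma, $r=\tau+\kappa-\kappa\circ\sigma$, where $\tau,\kappa$ are H\"older and $\tau$ depends only on $(x_k)_{k\ge0}$. We write $\tau_n$ for Birkhoff sums. The map $\Pi(x,t)=\varphi_{t+\kappa(x)}(\pi x)$ satisfies
\[
\Pi(x,t+\tau(x))=\Pi(\sigma x,t).
\]

Let $Y_a$ be the set of pasts $(x_k)_{k\le0}$ with $x_0=a$, and $Z_a$ the set of futures $(x_k)_{k\ge0}$ with $x_0=a$. We write $x=(y,z)\in Y_a\times Z_a$. The SRB measure corresponds to a Gibbs measure $m$ on $\Sigma$, with marginals $m^-$ and $m^+$ on pasts and futures. On $Y_a\times Z_a$ we have $m=\varpi\,m^-\otimes m^+$ with $\varpi$ positive and H\"older. Adding one symbol to a cylinder reduces its measure by at most a constant factor. The normalized transfer operator satisfies
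\begin{equation}\label{eq:L}
\cL^nv(z)=\int_{Y_{z_0}} v(\sigma^{-n}(y,z))\,\varpi(y,z)\,dm^-(y),
\end{equation}
and $\|\cL^nv-m^+(v)\|_\lambda\le C\lambda_1^n\|v\|_\lambda$ for some $\lambda_1\in(\lambda,1)$.

An \emph{unstable measure} is a probability $\rho$ on a strong unstable leaf, supported in a leaf ball of radius one, with a Lipschitz density. We denote the density by $\rho$ too, and its Lipschitz norm by $\|\rho\|$. Almost every point for $\rho$ is generic for $\mu_0$.

Suppose the leaf avoids the orbits of the unstable boundaries of the rectangles. Such leaves are dense. Then a bounded number of Markov plaques tile the support of $\rho$. Thus $\rho$ is a sum of a bounded number of measures, each the image of $g\,m^+|_{Z_a}$ under a map
\begin{equation}\label{eq:plaque}
z\mapsto\Pi((y_0,z),t_0(z)),\qquad \|g\|_\lambda\le C\|\rho\|,\quad\|t_0\|_\lambda\le C.
\end{equation}

Fix $z_a\in Z_a$ and define on $Y_a\times Z_a$
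\[
\Psi(y,z)=\sum_{k\ge1}\big[\tau(\sigma^{-k}(y,z))-\tau(\sigma^{-k}(y,z_a))\big].
\]
For a function $B$ on $Y_a\times Z_a$ put
\[
\Box B(y,y';z,z')=B(y,z)-B(y',z)-B(y,z')+B(y',z').
\]
The \emph{temporal distance} is
\begin{equation}\label{eq:theta}
\Theta=\Box\Psi=\sum_{k\in\Z}\Box(r\circ\sigma^k).
\end{equation}
Up to sign, it is the time by which a quadrilateral of strong stable and strong unstable paths through the four orbits fails to close. It is invariant under the shift and additive under subdivision of the quadrilateral.

Our main technical result is the following. Its proof occupies the last two sections.

\begin{proposition}\label{prop:bilinear}
Under Assumption~\ref{as} there are $C,c>0$ such that for every symbol $a$, every $|b|\ge1$ and every bounded measurable $f$,
\[
\int_{Z_a}\Big|\int_{Y_a}e^{ib\Psi(y,z)}f(y)\,dm^-(y)\Big|\,dm^+(z)\le C|b|^{-c}\|f\|_\infty .
\]
\end{proposition}

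\section{Weighted correlations for the inviscid flow}\label{sec:weight}

For an unstable measure $\rho$ and a smooth function $F$, let
\[
\cC_\theta(t)=\int e^{-\theta V_t(p)}F(\varphi_tp)\,d\rho(p).
\]

\begin{proposition}\label{prop:weight}
There are $\theta_0,\delta>0$ and numbers $s(\theta)=O(\theta)$, independent of $\rho$ and $F$, such that for $0\le\theta\le\theta_0$ and $t\ge0$,
\[
\big|\cC_\theta(t)-\Lambda_\theta e^{s(\theta)t}\big|\le Ce^{-\delta t}\|\rho\|\,\|F\|_{C^6}.
\]
Here $\Lambda_\theta=\Lambda_\theta(\rho,F)$ does not depend on $t$, and $\Lambda_0=\mu_0(F)$.
\end{proposition}

Apply Sinai's lemma to write $V_{\tau(x)}(\Pi(x,0))=\psi+\kappa'-\kappa'\circ\sigma$, with $\psi$ depending only on the future. Then $Q(x,t)=V_t(\Pi(x,0))-\kappa'(x)$ satisfies
\begin{equation}\label{eq:Q}
Q(x,t+\tau(x))=\psi(x)+Q(\sigma x,t).
\end{equation}
The form $\alpha$ is H\"older and invariant. Hence $Q$ is smooth in $t$, and its $t$-derivatives are H\"older in $x$. Define
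\[
\cL_{s,\theta}v=\cL(e^{-s\tau-\theta\psi}v),\qquad b=\im s .
\]

\begin{lemma}\label{lem:dolg}
There are $\delta,b_0>0$ such that for $|\re s|\le\delta$, $0\le\theta\le\delta$ and $|b|\ge b_0$, the operator $\cL_{s,\theta}$ has spectral radius less than one, and $\|(1-\cL_{s,\theta})^{-1}\|_\lambda\le C|b|^2$.
\end{lemma}

\begin{proof}
Let $\|v\|_{(b)}=\|v\|_\infty+|v|_\lambda/|b|$, and suppose $\|v\|_{(b)}\le1$. Let $n$ be the least integer with $\lambda_1^n\le|b|^{-2}$. Express $\cL^n_{s,\theta}v$ by \eqref{eq:L}, and use
\[
\tau_n(\sigma^{-n}(y,z))=\tau_n(\sigma^{-n}(y,z_a))+\Psi(y,z)+O(\lambda^n).
\]
This gives
\[
\cL^n_{s,\theta}v(z)=\int e^{-ib\Psi(y,z)}f(y,z)\,dm^-(y)+O(e^{C\delta n}|b|^{-1}),
\]
where $\|f(y,\cdot)\|_\lambda\le Ce^{C\delta n}$. Split $Z_a$ into cylinders of length $\lceil\epsilon\log|b|\rceil$. On each of them freeze $z$ in $f$ and apply Proposition~\ref{prop:bilinear}. There are at most $C|b|^{C\epsilon}$ cylinders, so for a small fixed $\epsilon$,
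\begin{equation}\label{eq:L1}
\|\cL^n_{s,\theta}v\|_{L^1(m^+)}\le Ce^{C\delta n}|b|^{-c}.
\end{equation}

For every $j$ and $w$ we have the elementary bounds
\[
|\cL^j_{s,\theta}w|\le e^{C\delta j}\cL^j|w|,\qquad
|\cL^j_{s,\theta}w|_\lambda\le Ce^{C\delta j}\big(|b|\,\|w\|_\infty+\lambda^j|w|_\lambda\big).
\]
In particular $\|\cL^j_{s,\theta}\|_{(b)}\le Ce^{C\delta j}$. The first bound, the spectral gap of $\cL$ and \eqref{eq:L1} give $\|\cL^{2n}_{s,\theta}v\|_\infty\le Ce^{C\delta n}|b|^{-c}$. The second then gives
\[
\|\cL^{3n}_{s,\theta}v\|_{(b)}\le Ce^{C\delta n}|b|^{-c}.
\]
Since $n\le C\log|b|$, this is at most $1/2$ for small $\delta$ and large $b_0$. Now sum the Neumann series and compare the two norms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Suppose $\cL_{ib,0}$ had spectral radius one for some $b\ne0$. Then $e^{ib\tau}$ would be multiplicatively cohomologous to a constant \cite[Chapter 4]{PP}. The same would hold for all integer multiples of $b$, contrary to Lemma~\ref{lem:dolg}. At $s=\theta=0$, the eigenvalue $1$ is simple and isolated, and its $s$-derivative is $-m^+(\tau)\neq0$. Decrease $\delta$ and then choose $\theta_0$ small. By analytic perturbation theory, $(1-\cL_{s,\theta})^{-1}$ has exactly one pole in $|\re s|\le\delta$. This pole is simple and lies at a point $s(\theta)=O(\theta)$.

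All bounds below are uniform, so by continuity it is enough to treat one measure of the form \eqref{eq:plaque}. Let $\chi$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Put
\[
G(x,t)=\big(\chi(t)-\chi(t-\tau(x))\big)e^{-\theta Q(x,t)}F(\Pi(x,t)).
\]
This function is compactly supported in $t$, and by \eqref{eq:Q},
\[
\chi(t)e^{-\theta Q(x,t)}F(\Pi(x,t))=\sum_{n\ge0}e^{-\theta\psi_n(x)}G(\sigma^nx,t-\tau_n(x)).
\]
Insert the factor $\chi(t+t_0(z))$ in the definition of $\cC_\theta(t)$, which changes nothing for $t\ge C$. The two-sided Laplace transform of the resulting function, on the line $\re s=\delta$, is
\begin{equation}\label{eq:laplace}
\sum_{n\ge0}\int g_s(z)\,e^{-s\tau_n(z)-\theta\psi_n(z)}\,\hat G_s(\sigma^n(y_0,z))\,dm^+(z),
\end{equation}
where
\[
g_s=g\,e^{st_0+\theta Q((y_0,\cdot),t_0)},\qquad \hat G_s=\int e^{-st}G(\cdot,t)\,dt .
\]
In the strip $|\re s|\le\delta$ we have $\|g_s\|_\lambda\le C(1+|b|)\|\rho\|$. Integration by parts gives $\|\hat G_s\|_\lambda\le C(1+|b|)^{-5}\|F\|_{C^6}$.

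Replace the coordinates before $-j$ by a fixed admissible past, and take successive differences in $j$. This writes $\hat G_s=\sum_{j\ge0}G_{s,j}$, where $G_{s,j}$ depends only on the coordinates from $-j$ on, and $\|G_{s,j}\|_\infty\le C\lambda^j\|\hat G_s\|_\lambda$. For small $\delta$, the terms of \eqref{eq:laplace} with $n<j$ converge absolutely in the whole strip. The terms with $n\ge j$ add up to
\[
\sum_{j\ge0}\int\big[(1-\cL_{s,\theta})^{-1}g_s\big]\,e^{-s\tau_j-\theta\psi_j}\,G_{s,j}\circ\sigma^j\,dm^+ .
\]
So \eqref{eq:laplace} extends to the strip with at most a simple pole at $s(\theta)$, and is $O(|b|^{-2}\|\rho\|\|F\|_{C^6})$ for large $|b|$. Invert the transform and move the contour to $\re s=-\delta$ to obtain the estimate. Finally, $\Lambda_0=\mu_0(F)$ because $\rho$-almost every point is generic for $\mu_0$.
\end{proof}

\section{The viscous equation via a random time change}\label{sec:visc}

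In this section and the next, $h=\sqrt\nu$ is small, $P=P^\nu_1$ and $\varphi=\varphi_1$. We embed $M$ isometrically in a Euclidean space, so that vectors and matrices at different points can be compared. Let $\pr^{cs}$ and $\pr^u$ be the complementary projections onto $E^s\oplus\R X$ and $E^u$, and let $\beta_0$ be a H\"older exponent for them.

We use two standard facts about the diffusion. First, the Bakry--\'Emery tensor $\nu\,\mathrm{Ric}-\nabla X$ is bounded below uniformly in $\nu$. The reverse Poincar\'e inequality \cite[Section 4.7]{BGL} therefore gives
\[
\|\nabla Pf\|_\infty\le C_0h^{-1}\|f\|_\infty .
\]
Call $u$ \emph{regular} if $|u|\le1$ and $|\nabla u|\le C_0/h$. Then $Pf$ is regular whenever $|f|\le1$. Moving a point by $h^{1+c}$ changes the value of a regular function by $O(h^c)$.

Second, let $\xi_p$ be the centered Gaussian vector in $T_pM$ with covariance
\[
\Gamma(p)=2\int_0^1 D\varphi_t(\varphi_{-t}p)\,D\varphi_t(\varphi_{-t}p)^*\,dt,
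\]
which is smooth and uniformly positive definite. The diffusion started at $p$ is located at time one at $\varphi p+h\xi_{\varphi p}$, up to an error of mean size $O(h^2)$ \cite[Chapter 2]{FW}. With Taylor's formula this gives, for regular $u$ and $v\in T_pM$,
\begin{equation}\label{eq:step}
Pu(\exp_phv)=\E\,u\big(\exp_{\varphi p}h(D\varphi\,v+\xi_{\varphi p})\big)+O\big(h(1+|v|^2)\big).
\end{equation}

We first show that a point mass spreads along unstable leaves to a scale much larger than $h$.

\begin{lemma}\label{lem:spread}
There are $\epsilon\in(0,\frac14)$, independent of $h$, and an integer $n_0\le\log(1/h)$ with the following property. For every $p\in M$ there is a random unstable measure $\rho$ with
\begin{equation}\label{eq:rho}
\|\rho\|\le h^{-C},\qquad\int|\nabla\rho|\le h^{\epsilon-1},
\end{equation}
such that $P^{n_0}u(p)=\E\rho(u)+O(h^c)$ for all regular $u$.
\end{lemma}

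\begin{proof}
Let $n_0=\lfloor\epsilon_0\log(1/h)\rfloor$ and $p'=\varphi_{n_0}p$. Iterating \eqref{eq:step}, we get
\[
P^{n_0}u(p)=\E\,u(\exp_{p'}hv)+O(he^{Cn_0}),\qquad v=\sum_{k=1}^{n_0}D\varphi_{n_0-k}\,\xi_{\varphi_kp},
\]
with independent summands. The vector $\xi_{\varphi p}$ has, as an independent summand, a fixed small multiple of a standard Gaussian on $E^u$. Hence $v=v'+v^u$ with $v',v^u$ independent, where $v^u$ is Gaussian on $E^u(p')$ with covariance between $ce^{cn_0}$ and $Ce^{Cn_0}$.

Condition on $v'$ and put $p''=\exp_{p'}hv'$. Choose an isometry $\iota:E^u(p')\to E^u(p'')$ within $C(h|v'|)^{\beta_0}$ of the identity. Let $\exp^u$ be the exponential map of the unstable leaf. The mean distance between $\exp_{p'}hv$ and $\exp^u_{p''}(h\iota v^u)$ is at most $Ch^{1+\beta_0}e^{Cn_0}$.

Let $\rho$ be the conditional law of the latter point, cut off smoothly at a small fixed radius and normalized. If $\epsilon_0$ is small, all the errors are $O(h^c)$. The lower bound on the covariance gives $\|\rho\|\le h^{-C}$ and $\int|\nabla\rho|\le Ch^{-1}e^{-cn_0}$.
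\end{proof}

From then on, the unstable component of the noise can be discarded.

\begin{lemma}\label{lem:absorb}
Let $\rho$ be a compactly supported probability density on a strong unstable leaf, with $\int|\nabla\rho|\le Ch^{\epsilon-1}$. Let $v_p\in T_pM$ be centered Gaussian vectors whose covariance $S(p)$ has $\beta_0$-H\"older norm at most $\log^3(1/h)$ on the leaf. Then, for regular $u$,
\[
\int\E\,u(\exp_phv_p)\,d\rho=\int\E\,u(\exp_ph\,\pr^{cs}v_p)\,d\rho+O(h^c).
\]
\end{lemma}

\begin{proof}
Let $\ell=h^{1-\epsilon}$. A partition of unity on the leaf gives $\rho=\sum\rho_i$, where $\rho_i$ is supported in a ball of radius $\ell$ around a point $p_i$, and $\sum\int|\nabla\rho_i|\le C/\ell$. In that ball write $p=\exp^u_{p_i}w$ with $w\in E^u(p_i)$.

Realize all the $v_p$ as $S(p)^{1/2}$ times one standard Gaussian vector. Since $\|S^{1/2}-S'^{1/2}\|\le\|S-S'\|^{1/2}$, we have $\E|v_p-v_{p_i}|\le h^c$. Also $\ell^2\le h^{3/2}$. So, with error $O(h^c)$, the two integrands may be replaced by
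\[
\E\,u\big(\exp_{p_i}(w+hv_{p_i})\big)\quad\text{and}\quad\E\,u\big(\exp_{p_i}(w+h\,\pr^{cs}v_{p_i})\big).
\]
For fixed $v_{p_i}$, these differ by the translation of $w$ by $h\,\pr^uv_{p_i}$. This translation changes the density of $\rho_i$ in the variable $w$ by at most $Ch|v_{p_i}|\int(\rho_i+|\nabla\rho_i|)$ in $L^1$. Taking expectations and summing over $i$ gives $O(h^\epsilon\log^2(1/h))$.
\end{proof}

Let $v_{n,p}$ be the centered Gaussian vector with covariance
\[
S_n(p)=\sum_{j=0}^{n-1}L_j(p)\,\Gamma(\varphi_{-j}p)\,L_j(p)^*,\qquad L_j(p)=(D\varphi_j\,\pr^{cs})(\varphi_{-j}p),
\]
and set $u_n(p)=\E\,u(\exp_phv_{n,p})$. Each $L_j$ is a product of H\"older matrices along the backward orbit of $p$, and all its partial products are bounded. Changing one factor at a time, we find
\begin{equation}\label{eq:S}
\|S_n\|\le Cn,\qquad\|S_n(p)-S_n(p')\|\le Cn\sum_{j=0}^{n-1}d(\varphi_{-j}p,\varphi_{-j}p')^{\beta_0}.
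\end{equation}

\begin{lemma}\label{lem:iterate}
Let $\rho$ be an unstable measure satisfying \eqref{eq:rho}, and let $n\le2\log^2(1/h)$. Then $\rho(P^nu)=\rho(u_n\circ\varphi_n)+O(h^c)$ for regular $u$.
\end{lemma}

\begin{proof}
By bounded distortion, the density of $\rho_k=(\varphi_k)_*\rho$ satisfies $\int|\nabla\rho_k|\le Ch^{\epsilon-1}$. By \eqref{eq:S}, the H\"older norm of $S_k$ on unstable leaves is at most $Ck$. Apply \eqref{eq:step} and then Lemma~\ref{lem:absorb}. The vector $\pr^{cs}(D\varphi\,v_{k,p}+\xi_{\varphi p})$ has covariance $S_{k+1}(\varphi p)$, so for every regular $w$ and $k<n$,
\[
\rho_k\big((Pw)_k\big)=\rho_{k+1}(w_{k+1})+O(h^c).
\]
Take $w=P^{n-k-1}u$ and sum over $k$. The factor $n$ in the error is absorbed by decreasing $c$.
\end{proof}

\begin{proposition}\label{prop:time}
Let $n_1=\lceil\log(1/h)\rceil$, and let $\zeta$ be a standard normal variable. For every regular $u$ there is a smooth $F$, with $|F|\le1$ and $\|F\|_{C^6}\le h^{-C}$, such that
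\begin{equation}\label{eq:time}
\rho(P^{T+n_1}u)=\int\E\,F\big(\varphi_{T+h\zeta\sqrt{V_T(p)}}\,p\big)\,d\rho(p)+O(h^c)
\end{equation}
for all integers $0\le T\le\log^2(1/h)$ and all unstable measures satisfying \eqref{eq:rho}.
\end{proposition}

\begin{proof}
Let $n=T+n_1$ and $p'=\varphi_np$. In law, $v_{n,p'}$ is the independent sum of $v_{n_1,p'}$ and $D\varphi_{n_1}v_{T,\varphi_Tp}$. The stable component of the second vector has mean size at most $C\sqrt Te^{-cn_1}=O(h^c)$. Because $\alpha$ is invariant, its component along $X$ has variance
\[
\sum_{k=1}^T\Gamma(\varphi_kp)(\alpha,\alpha)=V_T(p).
\]
Put $t=h\zeta\sqrt{V_T(p)}$. By \eqref{eq:S}, $\|S_{n_1}(\varphi_tp')-S_{n_1}(p')\|\le Cn_1^2|t|^{\beta_0}$. With the coupling used in Lemma~\ref{lem:absorb}, the points
\[
\exp_{p'}(tX+hv_{n_1,p'})\quad\text{and}\quad\exp_{\varphi_tp'}(hv_{n_1,\varphi_tp'})
\]
are therefore at mean distance $O(h^{1+c})$. Hence $u_n(p')=\E\,u_{n_1}(\varphi_tp')+O(h^c)$.

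By Lemma~\ref{lem:iterate}, \eqref{eq:time} holds with $u_{n_1}\circ\varphi_{n_1}$ in place of $F$. This function does not depend on $T$ or $\rho$, and by \eqref{eq:S} its $\beta_0/2$-H\"older norm is at most $h^{-C}$. Mollifying it at the scale of a large fixed power of $h$ gives $F$.
\end{proof}

\section{Uniform contraction for the Markov operator}\label{sec:contr}

\begin{proposition}\label{prop:contr}
For small $h$ there is an integer $N\le C\log(1/h)$ such that $\osc P^Nf\le h^c\osc f$ for every bounded real $f$.
\end{proposition}

\begin{proof}
We may assume $|f|\le1$. Let $F$ be given by Proposition~\ref{prop:time} for $u=Pf$, and let $T=\lceil A\log(1/h)\rceil$ with $A$ large. We claim that the integral in \eqref{eq:time} equals $\mu_0(F)+O(h)$ for every $\rho$ satisfying \eqref{eq:rho}. By Lemma~\ref{lem:spread}, the claim gives $P^Nf=\mu_0(F)+O(h^c)$ everywhere, with $N=n_0+T+n_1+1$. This proves the proposition.

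Let $k(t,V)$ be the centered Gaussian density of variance $h^2V$:
\[
k(t,V)=\frac1{2\pi}\int e^{-ibt-\theta V}\,db,\qquad\theta=\theta(b)=\frac{h^2b^2}2 .
\]
Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. For $|t|\le1$ we have $cT\le V_{T+t}\le CT$ and $|V_{T+t}-V_T|\le C|t|$. It follows that
\[
\int\big|k(t,V_T)-\chi(t)k(t,V_{T+t})\big|\,dt\le Ch .
\]
Up to $O(h)$, the integral in \eqref{eq:time} is therefore
\begin{equation}\label{eq:fourier}
\frac1{2\pi}\iint\chi(t)e^{-ibt}\,\cC_{\theta(b)}(T+t)\,dt\,db .
\end{equation}

\textbf{Case 1}: $\theta>\theta_0$. Here $|\cC_\theta(T+t)|\le e^{-c\theta T}$. These frequencies contribute at most $Ch^{-1}e^{-c\theta_0T/2}$, which is less than $h$ if $A$ is large.

\textbf{Case 2}: $\theta\le\theta_0$, so that $|b|\le C/h$. The bounds on $\|\rho\|$ and $\|F\|_{C^6}$ do not depend on $A$. For large $A$, the error in Proposition~\ref{prop:weight} is thus at most $h^2$ at all times after $T-1$. Consequently
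\[
\cC_\theta(T+t)=e^{s(\theta)t}\cC_\theta(T)+O(h^2),
\]
and
\[
\cC_\theta(T)=\cC_0(T)+O(\theta T)=\mu_0(F)+O(h^2+\theta T).
\]
Since $s(\theta)=O(\theta)$, integration by parts gives
\[
\int\chi(t)e^{-ibt+s(\theta)t}\,dt=\hat\chi(b)+O\big(\theta(1+|b|)^{-4}\big).
\]
So the inner integral in \eqref{eq:fourier} is
\[
\mu_0(F)\hat\chi(b)+O\big(h^2+\theta T(1+|b|)^{-4}\big).
\]
Integrate over $|b|\le\sqrt{2\theta_0}/h$. As $\chi(0)=1$ and $\hat\chi$ decays rapidly, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Markov operators do not increase oscillation. Proposition~\ref{prop:contr} therefore gives
\[
\osc P^\nu_tf\le h^{c(t/N-1)}\osc f\le h^{-c}e^{-\gamma t}\osc f,
\]
where $\gamma$ is independent of $h$ because $N\le C\log(1/h)$. Since $\mu_\nu(P^\nu_tf)=\mu_\nu(f)$, this proves \eqref{eq:gap}. Applying \eqref{eq:gap} to eigenfunctions gives the statement on the spectrum.

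For \eqref{eq:mix}, let $\|f\|_{C^1},\|g\|_{C^1}\le1$. By linearity we may assume $g\ge0$. Use a partition of unity and disintegrate the volume along strong unstable plaques. This writes $g\,d\vol$ as an integral, against a bounded measure, of densities on plaques with bounded Lipschitz norm. Proposition~\ref{prop:weight} with $\theta=0$, applied to a mollification of $f$, gives
\[
\int g\,(f\circ\varphi_t)\,d\vol=\mu_0(f)\int g\,d\vol+O(e^{-ct}).
\]
Discard the plaques of mass less than $h^{1/2}$. After normalization, the others satisfy \eqref{eq:rho}. Let $t=n+t'\le\log^2(1/h)$, with $n$ an integer and $t'\in[0,1)$, and put $u=f\circ\varphi_{t'}$. Then $P^\nu_{t'}f=u+O(h)$ and $u_n=u+O(h\sqrt n)$. By Lemma~\ref{lem:iterate},
\begin{equation}\label{eq:short}
\int g\,P_t^\nu f\,d\vol=\mu_0(f)\int g\,d\vol+O(e^{-ct}+h^c).
\end{equation}

Let $t_*=2K\gamma^{-1}\log(1/\nu)$. For $t\ge t_*$, \eqref{eq:gap} implies \eqref{eq:mix} with rate $\gamma/2$. Comparing \eqref{eq:gap} with \eqref{eq:short} at $t=t_*$, $g=1$, we get $\mu_\nu(f)=\mu_0(f)+O(h^c)$. For $t\le t_*$ we have $h^c\le e^{-c't}$ with a fixed $c'>0$. So \eqref{eq:short} gives \eqref{eq:mix} in this range too, after decreasing $\gamma$.
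\end{proof}

It remains to prove Proposition~\ref{prop:bilinear}.

\section{Estimate of the temporal distance}\label{sec:temp}

Throughout this section Assumption~\ref{as}(a) holds. Place an admissible word $w$ so that it covers position $0$. The \emph{rectangle of $w$} is the set of sequences containing $w$ at that place. Let $\omega(w)$ be the maximum of $|\Theta|$ over the quadruples in this rectangle. By \eqref{eq:theta}, it does not depend on the placement. Extending $w$ on either side can only decrease $\omega(w)$.

\begin{proposition}\label{prop:doubling}
We have $\omega(w)>0$ for every word $w$. There are $C,c>0$ such that for every admissible extension $vwv'$, with $n=|v|+|v'|$,
\[
C^{-n}\omega(w)\le\omega(vwv')\le Ce^{-cn}\omega(w).
\]
\end{proposition}

The proof uses three lemmas. The first is a nonstationary normal form; compare \cite{GK} and \cite{TZ}.

\begin{lemma}\label{lem:normal}
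For $x\in\Sigma$ there are functions $\Xi^x=(\Xi^x_1,\Xi^x_2,\dots)$ on $Z_{x_0}$ with the following properties.
\begin{enumerate}
\item $\Xi_k^x(z)$ is continuous in $(x,z)$, is H\"older in $z$ uniformly in $x$, and vanishes at the future of $x$.
\item If $z_1=x_1$ and $\Xi=\Xi^{\sigma x}(\sigma z)$, then
\[
\Xi^x_k(z)=a_k(x)\,\Xi_k+p_{k,x}(\Xi_1,\dots,\Xi_{k-1}).
\]
Here $a_k(x)\neq0$, and $p_{k,x}$ is a polynomial of degree at most $d_k$ without constant term. Both are continuous in $x$.
\end{enumerate}
There are functions $H^x$ on $Y_{x_0}$ with the same properties for the inverse shift. Moreover:
\begin{enumerate}
\item[(3)] For every $K$ there are polynomials $B_x$, whose number of variables, degree and coefficients are bounded uniformly in $x$, such that
\[
|\Theta-\Box B_x(H^x,\Xi^x)|\le C_Ke^{-Kn}
\]
on all quadruples agreeing with $x$ on $[-n,n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
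\textbf{Jets.} A future $z$ determines a stable arc in $D_a$, and a past $y$ determines an unstable arc. They cross at $\pi(y,z)$. On these arcs, slightly extended, define
\[
t_z(p)=\sum_{k\ge0}\big[r(\cR^kp)-r(\cR^kp_z)\big],\qquad
t_y(p)=\sum_{k<0}\big[r(\cR^kp)-r(\cR^kp_y)\big].
\]
The iterates follow $z$ and $y$ respectively, and $p_z,p_y$ are arbitrary points of the arcs. By \eqref{eq:theta},
\begin{equation}\label{eq:tt}
\Theta=\Box\big[(t_y+t_z)(\pi(y,z))\big].
\end{equation}
By the stable manifold theorem, the arcs and these functions have uniformly bounded derivatives of every order. Their dependence on $y$ and $z$ is H\"older in $C^0$ (modulo constants), hence in every $C^k$ by interpolation.

For each $x$ choose coordinates $(\xi,\eta)$ on $D_{x_0}$, continuous in $x$ in the $C^\infty$ topology, in which the unstable and stable arcs of $x$ are $\{\eta=0\}$ and $\{\xi=0\}$. The stable arc of $z$ is a graph $\xi=g(\eta)$, and $t_z$ is a function $t(\eta)$, which we normalize by $t(0)=0$. Consider the list
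\[
g(0),\ g'(0),\ t'(0),\ g''(0),\ t''(0),\ \dots
\]
Subtract its value at the future of $x$, and call the result $J^x_1(z),J^x_2(z),\dots$

Suppose $z_1=x_1$. The arc of $z$ is the preimage under $\cR$ of the arc of $\sigma z$, and $t_z=r+t_{\sigma z}\circ\cR$ up to a constant. The map $\cR^{-1}$ preserves the axis $\{\eta=0\}$. With $J=J^{\sigma x}(\sigma z)$, the chain rule therefore gives
\begin{equation}\label{eq:jets}
\begin{aligned}
J^x_1(z)&=q_{1,x}(J_1),\\
J_k^x(z)&=a_{k,x}(J_1)J_k+q_{k,x}(J_1,\dots,J_{k-1}),\qquad k\ge2 .
\end{aligned}
\end{equation}
All these functions are smooth, $a_{k,x}$ never vanishes, and $q_{k,x}(0)=0$. Put $a_1(x)=q_{1,x}'(0)$ and $a_k(x)=a_{k,x}(0)$. If $\lambda_u,\lambda_s$ are the diagonal entries of $D\cR$ at the origin, then $a_k(x)$ equals $\lambda_u^{-1}\lambda_s^j$ for the entry $g^{(j)}(0)$, and $\lambda_s^j$ for the entry $t^{(j)}(0)$. In each case the products
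\[
a_k^{(n)}=a_k(\sigma^{-n}x)\cdots a_k(\sigma^{-1}x)
\]
tend to zero exponentially, and $|a_k^{(n)}|\ge C_k^{-n}$.

\textbf{Items (1) and (2).} Regard \eqref{eq:jets} as a map from a fiber over $\sigma x$ to a fiber over $x$. The first variable ranges over the unstable side of the rectangle and the others over $\R$. For a point of the fiber over $x$, a superscript $(n)$ denotes its image in the fiber over $\sigma^{-n}x$.

The usual linearization of one-dimensional contractions, $\Xi_1=\lim J_1^{(n)}/a_1^{(n)}$, is a smooth change of variable satisfying (2). Suppose $\Xi_{<k}=(\Xi_1,\dots,\Xi_{k-1})$ has been constructed. Set
\[
\hat J_k=J_k\prod_{n\ge1}\frac{a_{k,\sigma^{-n}x}(J_1^{(n-1)})}{a_k(\sigma^{-n}x)} .
\]
The product converges with all its derivatives. In this variable, \eqref{eq:jets} becomes $\hat J_k\mapsto a_k(x)\hat J_k+\hat q_x(\Xi_{<k})$ with $\hat q_x$ smooth. Write $\hat q_x=p_{k,x}+e_x$, where $p_{k,x}$ is the Taylor polynomial of degree $d_k$ at $0$, and put
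\[
\Xi_k=\hat J_k+\sum_{n\ge1}\frac{e_{\sigma^{-n}x}(\Xi_{<k}^{(n-1)})}{a_k^{(n)}} .
\]
By the triangular form (2), $\Xi^{(n)}_{<k}$ is a polynomial in $\Xi_{<k}$ of bounded degree whose coefficients are exponentially small in $n$. For large $d_k$ the series therefore converges with all derivatives on bounded sets. Substitution gives (2). The triangular change of variables $J\mapsto\Xi$ and its inverse are smooth, fix $0$, and are continuous in $x$. This gives (1).

\textbf{Item (3).} If $(y,z)$ agrees with $x$ on $[-n,n]$, then $\pi(y,z)$ is within $Ce^{-cn}$ of the origin. Replace the two graphs and the functions $t_y,t_z$ by Taylor polynomials of a large fixed degree. This changes $(t_y+t_z)(\pi(y,z))$ by $O(e^{-Kn})$. By the implicit function theorem, for large $n$ the result is a smooth function of finitely many jets, hence of finitely many components of $H^x(y)$ and $\Xi^x(z)$. By (1), these components are exponentially small in $n$. Let $B_x$ be a Taylor polynomial of this smooth function of sufficiently high degree, and use \eqref{eq:tt}. Bounded values of $n$ are absorbed in $C_K$.
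\end{proof}

\begin{lemma}\label{lem:approx}
For every $K$ there are $C,c>0$ such that, with $n=|v|+|v'|$,
\begin{align}
\omega(w)&\le C^{1+n}\big(\omega(vwv')+e^{-K|w|}\big),\label{eq:ap1}\\
\omega(vwv')&\le Ce^{-cn}\omega(w)+Ce^{-K|w|}.\label{eq:ap2}
\end{align}
\end{lemma}

\begin{proof}
Take $B_x$ from Lemma~\ref{lem:normal} with $2K$ in place of $K$. Give $\Xi_1$ weight $1$, and give $\Xi_k$ weight $d_k$ times that of $\Xi_{k-1}$. Let $\cE$ be the space of polynomials in $\Xi_1,\dots,\Xi_{k_0}$ without constant term and of weighted degree at most $d$. Here $k_0$ and $d$ are large enough to accommodate all the $B_x$. Fix a Euclidean norm on $\cE$. The substitution in Lemma~\ref{lem:normal}(2) defines invertible linear maps $G_x:\cE\to\cE$, continuous in $x$.

Consider the seminorms $\|p\|_x=\sup_z|p(\Xi^x(z))|$ and their kernels $\cN_x$. We have $G_x\cN_x\subset\cN_{\sigma x}$. The seminorms are continuous in $x$, so the set where $\dim\cN_x$ is minimal is open and contains a cylinder $O$. On $O$ the kernel varies continuously, and compactness gives $\dist(p,\cN_x)\le C\|p\|_x$.

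Suppose $\sigma^lx\in O$ for some $l\ge0$, and let $G^l_x=G_{\sigma^{l-1}x}\cdots G_x$. Minimality of the dimension forces $G^l_x\cN_x=\cN_{\sigma^lx}$. Hence
\[
\dist(p,\cN_x)\le C^{l}\dist(G_x^lp,\cN_{\sigma^lx})\le C^{1+l}\|G^l_xp\|_{\sigma^lx}.
\]
The H\"older norm of $p(\Xi^x)$, for a fixed exponent, is at most $C\dist(p,\cN_x)$. We conclude that
\begin{equation}\label{eq:uc}
\|p(\Xi^x)\|_{\text{H\"older}}\le C^{1+l}\sup\big\{|p(\Xi^x(z))|:z_0\dots z_l=x_0\dots x_l\big\}.
\end{equation}
The same argument applies to pasts.

Given $vwv'$, choose a sequence $x$ containing it, with $w$ occupying $[-i,j]$ and $|i-j|\le1$. Since $\Sigma$ is mixing, we can arrange that $\sigma^{j+l}x\in O$ for some $l$ with $|v'|\le l\le|v'|+C$, and likewise on the side of the past.

Delete from $B_x$ the monomials which do not involve both groups of variables; this does not affect $\Box B_x$. The function $B(y,z)=B_x(H^x(y),\Xi^x(z))$ then vanishes when $y$ or $z$ belongs to $x$. So each of its values is a value of $\Box B$ with one corner at $x$. It follows that
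\[
|B|\le\omega(vwv')+Ce^{-K|w|}\quad\text{on the rectangle of }vwv'.
\]
On the rectangle of $w$, the function $B(y,\cdot)$ is an element of $\cE$ evaluated at $\Xi^{\sigma^jx}(\sigma^jz)$, and similarly in the other variable. Apply \eqref{eq:uc} at $\sigma^jx$ to $B(y,\cdot)-B(y',\cdot)$, and then apply its analogue for pasts to $B(\cdot,z)$. For a quadruple in the rectangle of any extension of $w$ by $n'$ symbols, we obtain
\[
|\Box B|\le C^{1+n}e^{-cn'}\big(\omega(vwv')+e^{-K|w|}\big).
\]
On the rectangle of $w$ we also have $|\Theta-\Box B|\le Ce^{-K|w|}$. Taking $n'=0$ gives \eqref{eq:ap1}. Taking $v$ and $v'$ empty gives \eqref{eq:ap2}.
\end{proof}

\begin{lemma}\label{lem:lower}
There is $A>0$ such that $\omega(w)\ge e^{-A|w|}$ for every word $w$.
\end{lemma}

\begin{proof}
Since $E^s$ and $E^u$ are not jointly integrable, some small quadrilateral has nonzero temporal distance. The sides of the Markov rectangles, projected along the flow, cut it into a finite grid of cells, each of which projects into one rectangle. By additivity, $\Theta\ne0$ for some quadruple in some $R_a$.

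The cylinders of length $n+1$ cut the sides of this last quadrilateral into at most $e^{Cn}$ arcs. By additivity again, there is $A_0>0$ such that for every large $n$ some word $w_n$ of length $2n+1$ has $\omega(w_n)\ge e^{-A_0n}$.

Apply \eqref{eq:ap1} with $K=2A_0$. If $C^{1+|v'|}\le e^{A_0n}$, then
\[
\omega(w_nv')\ge e^{-2A_0n}-e^{-4A_0n}\ge e^{-3A_0n}.
\]
Given $w$, we can choose an admissible $v'$ which ends with $w$ and has length $|w|+O(1)$. The condition then holds for $n=C'|w|$ with a large fixed integer $C'$. Finally $\omega(w)\ge\omega(w_nv')$, because $w_nv'$ is an extension of $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:doubling}]
Apply Lemma~\ref{lem:approx} with $K=2A$. If $w'$ extends $w$ by one symbol, then $e^{-K|w|}\le\omega(w')$ by Lemma~\ref{lem:lower}. So \eqref{eq:ap1} gives $\omega(w)\le C\omega(w')$, and iteration proves the lower bound.

By \eqref{eq:ap2} and Lemma~\ref{lem:lower},
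\[
\omega(vwv')\le C\big(e^{-cn}+e^{-A|w|}\big)\omega(w).
\]
Thus there is $n_*$ such that adding $n_*$ symbols to a word of length at least $n_*$ divides $\omega$ by at least two. Iteration and monotonicity give the upper bound.
\end{proof}

\section{Dolgopyat's method for the oscillatory integral}\label{sec:dolg}

We now prove Proposition~\ref{prop:bilinear}. Fix $a$, write $Y=Y_a$ and $Z=Z_a$, and normalize $m^\pm$ to be probabilities on these sets. We may assume that $|f|\le1$ and that $b$ is large and positive.

\subsection{Dimension three}

For cylinders $I\subset Y$ and $J\subset Z$, let $\omega(I,J)$ be the value of $\omega$ on the word they form together. Let $\cJ(I)$ be the partition of $Z$ into maximal cylinders with $b\,\omega(I,J)\le1$. By Proposition~\ref{prop:doubling}, there is $c_0>0$ such that
\begin{equation}\label{eq:window}
c_0\le b\,\omega(I,J)\le1\qquad\text{for }J\in\cJ(I),
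\end{equation}
provided $b\,\omega(I,Z)>1$.

Fix $\delta>0$ much smaller than $c_0$. Choose $N$ such that adding $N$ symbols to $I$ or to $J$ multiplies $\omega(I,J)$ by at most $\delta$. Let $p_*>0$ be a lower bound for the relative measure of a subcylinder which is at most $N$ symbols longer. The \emph{children} of $I$ are its subcylinders with $N$ more symbols, and $Y$ has generation $0$. By Proposition~\ref{prop:doubling}, \eqref{eq:window} applies to all $I$ up to generation $k_0=\lfloor c\log b\rfloor$.

Choose $y_I\in I$ and put
\[
F_I(z)=\frac1{m^-(I)}\int_Ie^{ib(\Psi(y,z)-\Psi(y_I,z))}f(y)\,dm^-(y).
\]
By downward induction on the generation, we construct functions $H_I\ge|F_I|$ with the following property:
\begin{equation}\label{eq:cone}
\begin{gathered}
\text{if }b\,\omega(I,J)\le\delta,\text{ then }H_I\text{ is constant on }J\\
\text{and }\osc_JF_I\le4b\,\omega(I,J)H_I .
\end{gathered}
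\end{equation}
Here $\osc_J$ is the diameter of the image of $J$. In generation $k_0$ we can take $H_I=1$.

Suppose $H_{I'}$ has been constructed for the children $I'$ of $I$. Put $p_{I'}=m^-(I')/m^-(I)$ and
\[
f_{I'}=e^{ib(\Psi(y_{I'},\cdot)-\Psi(y_I,\cdot))}F_{I'},\qquad S=\Big(\sum p_{I'}H_{I'}^2\Big)^{1/2}.
\]
Then $F_I=\sum p_{I'}f_{I'}$ and $|F_I|\le S$. If $b\,\omega(I,J)\le1$, then $b\,\omega(I',J)\le\delta\,b\,\omega(I,J)\le\delta$. So all the $H_{I'}$ are constant on $J$, and
\begin{equation}\label{eq:oscf}
\osc_Jf_{I'}\le(1+4\delta)\,b\,\omega(I,J)H_{I'}\le2b\,\omega(I,J)H_{I'} .
\end{equation}

\begin{lemma}\label{lem:cancel}
Let $\eta=p_*\delta^2/2$. Every $J\in\cJ(I)$ contains a cylinder $J^*$, maximal among those with $b\,\omega(I,J^*)\le\delta$, on which $|F_I|\le(1-\eta)S$.
\end{lemma}

\begin{proof}
Choose a quadruple $(y_1,y_2;z_1,z_2)$ at which $\omega(I,J)$ is attained. Let $J_l$ be the maximal cylinder around $z_l$ with $b\,\omega(I,J_l)\le\delta$. If neither $J_1$ nor $J_2$ works, there are $z_l'\in J_l$ with $|F_I(z_l')|>(1-\eta)S$. At these two points,
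\[
\sum p_{I'}\big(H_{I'}^2-|f_{I'}|^2\big)+\sum p_{I'}|f_{I'}-F_I|^2=S^2-|F_I|^2\le p_*\delta^2S^2 .
\]
Hence $|f_{I'}-F_I|\le\delta S$ there, and $H_{I'}\le2S$, for every child $I'$.

Let $I_l$ be the child containing $y_l$, and put $\phi_l=b\,\Theta(y_l,y_I;z_2,z_1)$. Replacing $y_l$ by $y_{I_l}$ changes $\phi_l$ by at most $\delta$. By \eqref{eq:cone} for $I_l$ and by \eqref{eq:oscf} on $J_1$ and $J_2$,
\[
f_{I_l}(z_2')=e^{i\phi_l}f_{I_l}(z_1')+O(\delta S),
\]
with an absolute implied constant. Therefore $F_I(z_2')=e^{i\phi_l}F_I(z_1')+O(\delta S)$ for both $l=1$ and $l=2$, and so $|e^{i\phi_1}-e^{i\phi_2}|=O(\delta)$. But $|\phi_1-\phi_2|=b\,\omega(I,J)\in[c_0,1]$ by \eqref{eq:window}. This contradicts the choice of $\delta$.
\end{proof}

Let $\chi_I=1-\eta$ on the chosen cylinders $J^*$ and $\chi_I=1$ elsewhere, and put $H_I=\chi_IS$. Then $|F_I|\le H_I$. Property \eqref{eq:cone} follows from \eqref{eq:oscf}, since $\chi_I\ge1/2$ and $\chi_I$ is constant on every cylinder with $b\,\omega(I,J)\le\delta$. This completes the induction.

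Let $I_k(y)$ be the cylinder of generation $k$ containing $y$. The construction gives
\[
H_Y(z)^2=\int\prod_{k<k_0}\chi_{I_k(y)}(z)^2\,dm^-(y).
\]
Fix $y$. On each $J\in\cJ(I_k(y))$, the factors with index greater than $k$ are constant. The factor with index $k$ has mean at most $1-p_*\eta$ on $J$, because $J^*$ is at most $N$ symbols longer than $J$. Integrating out the factors in the order $k=0,1,\dots$, we obtain
\[
\int|F_Y|^2\,dm^+\le(1-p_*\eta)^{k_0}\le Cb^{-c}.
\]
This proves Proposition~\ref{prop:bilinear} under Assumption~\ref{as}(a). \qed

\subsection{Flows with a regular stable bundle}

Now let Assumption~\ref{as}(b) hold. The argument is a variant of the transversality argument of \cite{BW}.

Let $W_y$ be the local strong unstable disc through $\pi(y,z_a)$. Fix one of them, $W=W_{y_a}$, and let $\bar z\in W$ be the point on the local orbit of $\pi(y_a,z)$. For $p\in W$, let $\Phi(y,p)$ be the small time such that $\varphi_{\Phi(y,p)}(W_y)$ meets the local strong stable leaf of $p$. The mixed difference of $\Phi(y,\bar z)$ is $\pm\Theta$. So $\Psi\mp\Phi$ is a function of $y$ plus a function of $z$, and we may use $\Phi$ as the phase.

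The strong stable foliation is $C^{1+\beta}$. Hence the functions $\Phi(y,\cdot)$ are bounded in $C^{1+\beta}$, and $\ell(y,z)=d_p\Phi(y,\bar z)$ is continuous. Suppose $y$ and $y'$ agree on $[-k,0]$. By the shift invariance of $\Theta$, the difference $\ell(y,z)-\ell(y',z)$ is the image of the corresponding difference at $\sigma^{-k}(y,z)$ and $\sigma^{-k}(y',z)$ under a linear map. This map depends only on $z$ and the common word, and its inverse has norm at most $C^k$.

Let $o(z)$ be the diameter of the image of $\ell(\cdot,z)$. It is a continuous function on the set of all futures. If $o(z)=0$, then $o$ vanishes on all preimages of $z$, which are dense, and so $o\equiv0$. The stable holonomies between weak unstable plaques of a rectangle then preserve $E^u$. By invariance and continuity, so do all stable holonomies. This is joint integrability, which we have excluded. Therefore $o\ge c>0$.

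By uniform continuity, there is $N$ with the following property. For every $z$, every covector $\xi$ and every cylinder $I\subset Y$ of length $k$, some subcylinder of length $k+N$ satisfies $|\ell(\cdot,z)-\xi|\ge C^{-k}$. Such a subcylinder has relative measure bounded below. Applying this at the lengths $1,1+N,1+2N,\dots$ gives
\begin{equation}\label{eq:frost}
m^-\{y:|\ell(y,z)-\xi|\le\epsilon\}\le C\epsilon^c .
\end{equation}

Work in a chart on $W$. Cover the set of points $\bar z$, with bounded overlap, by balls of radius $R=b^{-1+\beta/4}$ centered in this set. The image of $m^+$ is at most a constant times Lebesgue measure. On the ball centered at $\bar z$, linearizing the phase costs $O(bR^{1+\beta})=O(b^{-\beta/2})$. After linearizing, expand the square and integrate over the whole ball. The mean square of the inner integral is then at most
\[
C\iint\min\Big(1,\frac1{bR\,|\ell(y,z)-\ell(y',z)|}\Big)\,dm^-(y)\,dm^-(y').
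\]
By \eqref{eq:frost} and $bR=b^{\beta/4}$, this is $O(b^{-c})$. Summing over the balls proves Proposition~\ref{prop:bilinear} under Assumption~\ref{as}(b). \qed

\end{document}
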